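# Jacobian algebras of symmetric quivers and threefold flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ladkani showed that the Jacobian algebras of closed surfaces are finite-dimensional and symmetric, with singular Cartan matrix. We study the complementary class. We show that a finite-dimensional Jacobian algebra over ℂ is weakly symmetric with nonsingular Cartan matrix if and only if its quiver is symmetric. We then classify these algebras for all connected quivers with at least five vertices and arbitrary formal potentials: they are exactly the contraction algebras of crepant resolutions of isolated compound Du Val singularities. This proves the finite-dimensional case of the quiver form of the Brown–Wemyss Realisation Conjecture in that range.

## 1. Introduction

We work over ℂ. Path algebras are complete, ideals are closed, and paths compose from left to right. A potential is *reduced* if all its cycles have length at least 3. Loops and 2-cycles are allowed in quivers. A quiver is *symmetric* if it has as many arrows $i\to j$ as $j\to i$, for all $i,j$.

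Ladkani [L] proved that closed surfaces give finite-dimensional symmetric Jacobian algebras, found that their Cartan determinants vanish, and proposed studying (weakly) symmetric Jacobian algebras in general.

A second source of such algebras is birational geometry. A crepant resolution of a complete local isolated compound Du Val (cDV) singularity has a *contraction algebra* [DW, W]. This is a finite-dimensional symmetric algebra, and it is the Jacobian algebra of a symmetric quiver with one vertex for each exceptional curve. The Realisation Conjecture of Brown and Wemyss predicts a converse. It is stated for one vertex in [BW1] and taken up for several vertices in [Z]. The best previous results are the following.

* **One vertex.** The conjecture holds. Brown and Wemyss proved types A and D [BW1] and classified single-curve flops [BW2]. Bi settled the remaining type E case [Bi].
* **Several vertices.** Zhang [Z] proved it for "Type A" potentials. These live on the doubled $A_n$ quiver with at most one loop at each vertex, and certain of their coefficients are assumed nonzero.

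Our results assume nothing about the shape of the symmetric quiver or the coefficients of the potential.

**Theorem A.** *Let $W$ be a reduced potential on $Q$ with $\Lambda=\operatorname{Jac}(Q,W)$ finite-dimensional. The following are equivalent.*

1. *$Q$ is symmetric.*
2. *$\Lambda$ is weakly symmetric and its Cartan matrix is nonsingular.*
3. *$\Lambda$ is weakly symmetric and $\tau$-tilting finite.*

*In this case the Cartan matrix is positive definite, and the $g$-vector fan is the chamber fan of a finite crystallographic arrangement.*

**Theorem B.** *Let $Q$ be a connected symmetric quiver with $n\ge5$ vertices. Let $W$ be a reduced potential with $\Lambda=\operatorname{Jac}(Q,W)$ finite-dimensional. Then $\Lambda$ is isomorphic to the contraction algebra of a crepant resolution of an isolated cDV singularity. In particular, $\Lambda$ is a symmetric algebra.*

The proof also gives explicit ADE normal forms up to derived equivalence (Theorem 7.1). Combining Theorem B with the Donovan–Wemyss conjecture, now a theorem [JKM], gives the following.

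**Corollary C.** *Let $n\geq5$. Derived equivalence classes of connected, weakly symmetric, finite-dimensional Jacobian algebras with $n$ simple modules and nonsingular Cartan matrix correspond bijectively to isomorphism classes of complete local isolated cDV singularities having a crepant resolution with $n$ exceptional curves.*

Theorem A holds for every $n$. We do not settle realisation for $n=2,3,4$.

**Method.** Theorem A attaches a finite root system to $\Lambda$. The classification of Cuntz and Heckenberger [CH], which is computer-assisted, lets us mutate to a star-shaped quiver. We then present the algebra by three plane curve germs and a noncommutative interaction term. A deformation argument bounds the degrees of the germs, and Hamiltonian changes of variables remove the interaction.

The resulting algebras are of the kind studied in [CKV, Ka]. The reduction along arms in §4 is analogous to Zhang's monomialisation [Z]. For one vertex, a reduction to three one-variable series appears in [Bi].

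## 2. The root system

Let $\Gamma$ be the complete Ginzburg algebra of $(Q,W)$, and put $\mathcal C=\operatorname{per}\Gamma/D_{fd}\Gamma$. This is a Hom-finite 2-Calabi–Yau category with a cluster-tilting object $T=\bigoplus T_i$ such that $\operatorname{End}T=\Lambda$ [Am, KY]. The classes of the simple modules in $K_0(\operatorname{per}\Gamma)=\mathbb Z^n$ are, up to sign, the columns of the antisymmetrised adjacency matrix $B$ of $Q$. Hence $K_0(\mathcal C)=\mathbb Z^n/\operatorname{im}B$.

We use the following standard facts, for any cluster-tilting object $T'$.

* **(a)** A rigid object $X$ has a minimal triangle $T'_1\to T'_0\to X\to\Sigma T'_1$ with $T'_0,T'_1\in\operatorname{add}T'$ having no common summand. It is determined by its index $[T'_0]-[T'_1]$ [DK].
* **(b)** Rigid objects correspond to two-term presilting complexes over $\operatorname{End}T'$, and indices correspond to $g$-vectors. Cluster-tilting objects correspond to silting complexes, and so to functorially finite torsion classes. Mutations are the covering relations among these classes [AIR].
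* **(c)** For a $\tau$-tilting finite algebra the $g$-vector cones cover $\mathbb R^n$. A nonzero $\theta$-semistable module exists exactly when $\theta$ is not interior to a maximal cone [DIJ, BST].

Since $\operatorname{Hom}(T,\Sigma^2T_i)$ is the $i$-th injective module, $\Lambda$ is weakly symmetric if and only if $\Sigma^2T_i\cong T_i$ for all $i$.

### Proof of Theorem A

**(2)⇒(1).** As $\Sigma^2T_i\cong T_i$, the function $Y\mapsto\dim\operatorname{Hom}(T_i,Y)-\dim\operatorname{Hom}(T_i,\Sigma Y)$ is additive on triangles. So the Cartan matrix annihilates $\operatorname{im}B$. Thus $B=0$.

**(3)⇒(2).** A two-term presilting complex $P$ has the same $g$-vector $g$ as its Nakayama twist $\nu P$, so $\nu P\cong P$. Hence $\operatorname{Hom}(P,P[-1])\cong D\operatorname{Hom}(P,P[1])=0$. The Cartan form therefore takes the value $\dim\operatorname{End}P$ at $g$. By (c), every lattice vector is a $g$-vector. This integral form is thus positive definite.

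**(1)⇒(3).** Now $K_0(\mathcal C)=\mathbb Z^n$. The $n$ summands of any $T'$ generate this group, so they form a basis. The index of $X$ with respect to $T'$ is just the coordinate vector of $[X]$. By (a), $\Sigma^2X\cong X$ for every rigid $X$. So $\Lambda$ is weakly symmetric, and $\operatorname{Hom}(\Sigma T,T)=0$.

Put $h(X)=\dim\operatorname{Hom}(X,T)$. Let $\mathsf t'\Lambda$ be the torsion submodule of $\Lambda$ for the torsion class of $T'$. For $X\in\operatorname{add}T'$, with two-term complex $P_X$, we have
$$\operatorname{Hom}(X,T)=\operatorname{Hom}(P_X,\Lambda)=\operatorname{Hom}(P_X,\mathsf t'\Lambda),\qquad \operatorname{Hom}(P_X,\mathsf t'\Lambda[1])=0.$$
The first equality uses $\operatorname{Hom}(\Sigma T,T)=0$. Hence $h(X)=\langle[X],\underline{\dim}\,\mathsf t'\Lambda\rangle$.

Let $T'=U\oplus X'$ and $T''=U\oplus X''$ be related by mutation, with exchange triangles $X'\to U_1\to X''$ and $X''\to U_2\to X'$. We claim that $\mathsf t'\Lambda\neq\mathsf t''\Lambda$.

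Otherwise $h(U_1)=h(U_2)=h(X')+h(X'')$. By exactness, every map $X'\to T$ then factors through $U_1$, and every map $X''\to T$ factors through $U_2$. Some $[T_i]$ has a nonzero $X'$-coordinate in the basis $T'$. Its $X''$-coordinate in the basis $T''$ is the negative of this, so we may assume the former is positive. Then $X'$ occurs in the minimal right $\operatorname{add}T'$-approximation of $T_i$. The factorisation through $U_1$ contradicts minimality. This proves the claim.

So $\dim\mathsf t'\Lambda$ strictly decreases along descending mutations, and descending mutation sequences have length at most $\dim\Lambda$. If $\mathcal T_1\subsetneq\mathcal T_2$ are functorially finite torsion classes, some descending mutation of $\mathcal T_2$ still contains $\mathcal T_1$ [AIR, Theorem 2.35]. Thus every such class is reached from $\operatorname{mod}\Lambda$ in at most $\dim\Lambda$ steps. This proves (3).

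**The arrangement.** Let $\mathcal H$ be the finite set of coordinate hyperplanes of all the bases $T'$. By (a), each maximal cone lies on one side of each hyperplane of $\mathcal H$. So, by (c), the maximal cones are the closed chambers of $\mathcal H$. Let $\Phi$ be the set of primitive integral linear forms defining these hyperplanes. The inward normals of each chamber form a $\mathbb Z$-basis of the dual lattice, so $(\mathcal H,\Phi)$ is crystallographic in the sense of [Cu]. ∎

We call the elements of $\Phi$ *roots*. The simple roots $\alpha_i$ of the chamber of $T$ are the dimension vectors of the simple modules. Fact (c) gives a test for roots.

> **(R)** Let $0\neq\beta\in\mathbb N^n$. If nonzero $\theta$-semistable modules exist for all rational $\theta$ in a nonempty open subset of $\beta^\perp$, then $\beta$ is a multiple of a root.

**Proposition 2.1.** *For each chamber there is a symmetric quiver with reduced potential whose Jacobian algebra is finite-dimensional, is derived equivalent to $\Lambda$, and has root system $\Phi$ with the simple roots of that chamber.*

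*Proof.* The corresponding $T'$ lifts to a two-term silting object $\widetilde P$ of $\operatorname{per}\Gamma$ [BY]. By Van den Bergh's theorem, the derived endomorphism algebra of a silting object of $\operatorname{per}\Gamma$ is again a Jacobi-finite Ginzburg algebra [HK, Example 4.22]. So $\Lambda'=\operatorname{End}\widetilde P=\operatorname{End}T'$ is Jacobian.

Since $H^{-1}\Gamma=\operatorname{Hom}(\Sigma T,T)=0$, the functor $-\otimes^L_\Gamma\Lambda$ is fully faithful on two-term objects [BY, Appendix]. Thus $\Lambda'$ is the endomorphism algebra of a two-term silting complex over $\Lambda$. That complex is tilting, by the argument for (3)⇒(2).

By (b), the fan of $\Lambda'$ is the same fan written in the basis $T'$. The algebra $\Lambda'$ is weakly symmetric, because $\Sigma^2$ fixes the summands of $T'$. So its quiver is symmetric by Theorem A. ∎

## 3. Choosing a chamber

Suppose the underlying graph of $Q$ is a tree, with one pair of opposite arrows for each edge. For an edge $e$ at a vertex $j$, let $X_e$ be the 2-cycle along $e$ based at $j$. Call $j$ *regular* if either

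* $j$ has exactly one loop $\ell$, and every $\ell X_e$ has nonzero coefficient in $W$; or
* $j$ has no loop, and every $X_eX_{e'}$ with $e\ne e'$ has nonzero coefficient in $W$.

**Lemma 3.1.** *Let $Q$ be symmetric and $\operatorname{Jac}(Q,W)$ finite-dimensional. Here $W$ may have quadratic terms in the loops, but no other terms of length less than 3. Let $i\neq j$.*

1. *If there are at least $k$ arrows $i\to j$, then $\alpha_i+k\alpha_j$ is a root.*
2. *Suppose $a:i\to j$ and $a^*$ are the only arrows between $i$ and $j$. Let $\Lambda_j$ be the Jacobian algebra of the part of $W$ involving only loops at $j$. Let $a\varphi a^*$ be the sum of the terms of $W$ of this shape with $\varphi$ a series in the loops at $j$. If $\dim\Lambda_j/(\varphi)\ge k$, then $\alpha_i+k\alpha_j$ is a root.*
3. *Suppose the graph is a tree as above, $j$ has no loop, and $e,e'$ join $j$ to distinct vertices $i,i'$. If $X_eX_{e'}$ has coefficient zero, then $\alpha_i+2\alpha_j+\alpha_{i'}$ is a root.*

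*Proof.* For (1), take a module with top $S_i$ and radical $S_j^k$. For (2), put ℂ at $i$ and a $k$-dimensional quotient of $\Lambda_j/(\varphi)$ at $j$, and let $a$ send $1$ to $1$. In both cases all proper submodules are supported at $j$. So the module is stable for all $\theta$ on the relevant hyperplane with $\theta_j<0$.

For (3), take the uniserial representation along $i\to j\to i'\to j$. The only cycle that could give a relation acting nontrivially on it is $X_eX_{e'}$. It is stable when $\theta_j<0$ and $\theta_j+\theta_{i'}<0$.

In each case apply (R). ∎

**Proposition 3.2.** *Let $(Q,W)$ be as in Theorem B. After applying Proposition 2.1, the graph of $Q$ is a tree with one pair of arrows per edge, and one of the following holds.*

* **(I)** *The graph is a path or a star with three arms, and every vertex is regular.*
* **(II)** *The graph is a path with exactly one irregular vertex $0$, which is adjacent to an end. If $w$ is its neighbour on the long side, then $\alpha_w+2\alpha_0$ is not a root.*
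* **(III)** *The graph is a path with exactly one irregular vertex $0$, which is an end.*

*In cases (II) and (III), all coefficients of all roots are at most 2.*

*Proof.* By Lemma 3.1(1), $\Phi$ is irreducible. By [CH] and [CL, Theorem 3.7], an irreducible crystallographic root system of rank $n\ge5$ is one of:

* $A_n$ or $B_n$;
* $\{\pm e_i\pm e_j\}\cup\{\pm2e_i:i\in Z\}$, for a subset $Z\subseteq\{1,\dots,n\}$;
* a restriction of $E_6$, $E_7$ or $E_8$, obtained by deleting the coordinates at a set $J$ of nodes and making the nonzero vectors primitive.

In the last case only the Weyl conjugacy class of $J$ matters. Here $|J|\le1,2,3$ respectively, and in these ranges the class is determined by the Dynkin type of $J$. In Bourbaki numbering, every such type occurs inside $\{1\}$, $\{1,6,7\}$, $\{1,6,7,8\}$ respectively. So we can choose $J$ to avoid the trivalent node and its three neighbours. Then $J$ together with any three other nodes spans a diagram whose components have type A. Hence every root with a coefficient greater than 1 has support of size at least 4.

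The same conclusion holds for $A_n$. It also holds when $|Z|\le n-3$: arrange that $n-2,n-1,n\notin Z$, and use the usual base of $D_n$.

If $|Z|\ge n-2$, arrange that $n-1,n\in Z$. Use the base $e_i-e_{i+1},\,2e_n$, and let $0$ be the vertex of $e_{n-1}-e_n$. For $B_n$, use the usual base and let $0$ be the vertex of $e_n$. In these two cases all coefficients are at most 2, and a root of the form $\alpha_i+2\alpha_j$ or $\alpha_i+2\alpha_j+\alpha_{i'}$ has $j=0$. In the first of them, $\alpha_w+2\alpha_0$ is not a root.

In every case, the pairs for which $\alpha_i+\alpha_j$ is a root form the asserted tree. The new quiver is connected and symmetric, so Lemma 3.1(1) shows that this tree is its graph and that its arrows between distinct vertices are single. Parts (2) and (3) show that all vertices are regular, except possibly $0$ in the last two cases. If $0$ is also regular, we are in case (I). ∎

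## 4. A presentation by three plane curves

A *branch* is a series $f\in\mathbb C[[x,t]]$ with zero constant term and nonzero linear part. Its *degree* is the order of $f(x,0)$, possibly $\infty$. An *arm* is a sequence $(f_1,\dots,f_k)$ of branches, with $k\geq1$. Its degree is the sum of their degrees.

The *arm algebra* is the $\mathbb C[[x,t]]$-algebra with vertices $0,\dots,k-1$, arrows $a_j:j-1\to j$ and $a_j^*:j\to j-1$, and relations
$$a_ja_j^*=f_je_{j-1},\qquad a_j^*a_j=f_je_j\quad(1\le j<k),\qquad f_ke_{k-1}=0.$$
We view it as a ℂ-algebra with two loops at each vertex, which commute with each other and with the arrows.

Given three arms $\mathbf f$, glue their algebras freely at the vertex $0$, and call the result $\mathbb A(\mathbf f)$. Arm $i$ contributes loops $x_i,t_i$ at $0$. Let $E(x,y,t)$ be a cyclic series of order at least 2 in three noncommuting variables. Define $\Lambda(\mathbf f;E)$ as the quotient of $\mathbb A(\mathbf f)$ by
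$$t_1-t_3=\partial_xE,\qquad t_2-t_3=\partial_yE,\qquad x_1+x_2+x_3=-\partial_tE. \tag{4.1}$$
The right sides are evaluated at $(x,y,t)=(x_1,x_2,t_3)$.

**Proposition 4.1.** *In each case of Proposition 3.2 there is a vertex-preserving isomorphism $\Lambda\cong\Lambda(\mathbf f;E)$, with $E$ of order at least 3, such that the following holds.*

* **(I)** *The first branch of each arm has degree 1. Either each arm has at least two branches, or arms 1 and 2 are both $(x)$.*
* **(II)** *Arm 1 has two branches, arm 2 has at least three, and arm 3 is $(t)$.*
* **(III)** *Arm 1 is one branch of degree 2, arm 2 has at least three branches, and arm 3 is one branch of degree at least 2. Moreover, $E$ has order at least 4.*

*Proof.* In case (I), let $0$ be the trivalent vertex, or an end if the graph is a path. Give loops degree 2 and other arrows degree 1.

**Step 1: terms of degree 4.** At a regular vertex without a loop, add a loop $\ell$ and a term $\ell^2$. This does not change the Jacobian algebra.

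At each regular vertex, a substitution $\ell\mapsto\ell+\sum\kappa_eX_e$ now removes all terms $X_eX_{e'}$ with $e\neq e'$, and leaves every $\ell X_e$ with nonzero coefficient. For an added loop, this means solving for prescribed nonzero products $\kappa_e\kappa_{e'}$. For an original loop it means, after rescaling, solving for prescribed sums $\kappa_e+\kappa_{e'}$. Both are possible because the valency is at most 3.

Number an arm of the tree $1,\dots,k-1$ outwards, with loops $\ell_j$. Put $X_j=a_ja_j^*$ and $X_k=0$. Call the loops at $0$ and the cycles $X_1$ of the arms *letters*. After rescaling outwards along the tree, the degree 4 part $W_4$ has the form
$$M+\sum_{\text{arms}}\ \sum_{j=1}^{k-1}\Big(\ell_j(X_{j+1}-a_j^*a_j)+H_j(\ell_j)+\tfrac12g_{j+1}X_{j+1}^2\Big). \tag{4.2}$$
Here $M$ is quadratic in the letters, the $H_j$ are quadratic, and $g_j\in\mathbb C$. Put $\ell_0=\partial_{X_1}M$ and $g_1=0$. The relations along the arm are
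$$(\ell_{j-1}+g_jX_j)a_j=a_j\ell_j,\quad a_j^*(\ell_{j-1}+g_jX_j)=\ell_ja_j^*,\quad X_{j+1}=a_j^*a_j-H_j'(\ell_j). \tag{4.3}$$

**Step 2: higher terms.** Modulo the relations (4.3) of $W_4$, every cycle is a combination of words in the letters and powers of the $\ell_j$. Indeed, let $j\geq1$ be the outermost vertex that the cycle visits on some arm. Unless the cycle is a power of $\ell_j$, each visit has the form
$$a_j\ell_j^ra_j^*=(\ell_{j-1}+g_jX_j)^rX_j.$$
If $j=1$, this is a polynomial in the letters. If $j\geq2$, the last relation of (4.3) eliminates $X_j$ and so lowers $j$.

We can therefore remove all other terms of $W$, degree by degree, using substitutions that raise degree. So we may assume that $W$ itself has the form (4.2), where now $M$ and the $H_j$ are arbitrary series with unchanged quadratic parts. The relations along the arms are still (4.3).

**Step 3: branches.** In $\mathbb C[[u,v]]$ put $f_1=u$, $\lambda_0=v$, and
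$$\lambda_j=\lambda_{j-1}+g_jf_j,\qquad f_{j+1}=f_j-H_j'(\lambda_j).$$
Each of $(f_j,\lambda_{j-1})$ and $(f_j,\lambda_j)$ is a coordinate system, so the $f_j$ are branches.

By (4.3), $\ell_j$ commutes with $a_j^*a_j$, and $\ell_0$ commutes with $X_1$. Define loops $u,v$ at vertex $j\geq1$ by $(f_j,\lambda_j)=(a_j^*a_j,\ell_j)$, and at vertex $0$ by $(u,v)=(X_1,\ell_0)$. Then (4.3) becomes precisely the set of relations of the arm algebra.

So $\Lambda$ is obtained by gluing the arm algebras and the loops at $0$, and then imposing $v=\partial_{X_1}M$ for each arm and $\partial_\ell M=0$ for each loop $\ell$ at $0$.

**Step 4: the centre.** Write $X,Y,Z$ for the cycles $X_1$ of arms 1, 2, 3. Write $u_i,v_i$ for the coordinates of Step 3 on arm $i$.

*Case (I).* Call the loop at $0$ $t$. Substitutions in $t$ remove $Z$ from all terms of order at least 3, giving
$$M=t(X+Y+Z)+\tfrac12(c_1X^2+c_2Y^2+c_3Z^2+ht^2)+E(X,Y,t).$$
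Put $t_i=v_i-c_iu_i$, $x_1=u_1$, $x_2=u_2$ and $x_3=u_3+ht_3$. This gives (4.1). For a path, omit $X$ and $Y$, and take arms 1 and 2 to be $(x)$.

*Cases (II) and (III).* Let arm 2 be the long arm, and take arm 3 to be $(t)$. For $E=E(x,y)$, the relations (4.1) then eliminate $x_3$ and say $t_1=\partial_xE$, $t_2=\partial_yE$.

Suppose the quadratic part of $M$ pairs $Y$ with a nonzero linear combination $\ell$ of loops. Substitutions in $\ell$ then remove every term containing $Y$ other than $\ell Y$. Put $y=\ell$ and $(x_2,t_2)=(v_2,-u_2)$. If there is no such pairing, put $y=Y$ and $(x_2,t_2)=(u_2,v_2-c_2u_2)$, where $c_2/2$ is the coefficient of $Y^2$.

In case (II), Lemma 3.1(2) shows that $0$ has at most one loop, and that such a loop is paired with $Y$. Irregularity says that $Xy$ has coefficient zero. Put $(x_1,t_1)=(u_1,v_1-c_1u_1)$, where $c_1/2$ is the coefficient of $X^2$. Let $E(X,y)$ be the part of $M$ of order at least 3. This is the required presentation.

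In case (III), Lemma 3.1(2) gives $\dim\Lambda_0/(\varphi)\le2$. As $0$ is irregular, it has exactly one loop $x$ other than the possible $\ell$. Take arm 1 to be $(t)$, and let $E(x,y)$ be the part of $M$ of order at least 3. Then
$$\Lambda_0/(\varphi)=\mathbb C[[x]]/\big(\partial_xE(x,0),\ \partial_yE(x,0)\big).$$
So $x^3$ or $x^2y$ occurs in the cubic part $E_3$.

Cyclic cubics in two variables can be identified with binary cubic forms. After adding a suitable multiple of $y^3$, the form $E_3$ has distinct roots, and so is a sum of two cubes. A substitution $x\mapsto\lambda x+\mu y$ with $\lambda\neq0$ does not change the algebra. Using one, we obtain
$$E_3=\tfrac13(b_1x^3+b_2y^3+b_3z^3),\qquad z=-x-y,\quad b_1\ne0.$$
Here $b_3=0$ if one of the two cubes is a multiple of $y^3$. Replacing each $t_i$ by $t_i-b_ix_i^2$ removes $E_3$ and gives the stated degrees. ∎

## 5. Roots that survive the interaction

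Fix an integer $m\ge1$. The *$m$-weight* gives the $t$-variables weight $m$ and the $x$- and $y$-variables weight 1. For a branch $f$ put $d(f)=\min(\deg f,m)$. This is the least weight of a term of $f$.

Let $p_i^{(m)}$ be the sum of the $d(f)$ over arm $i$. Let $\Delta^{(m)}$ be the star graph whose $i$-th arm has $p_i^{(m)}-1$ vertices besides the centre.

Let $\alpha$ be a positive real root of $\Delta^{(m)}$ with central coefficient $d>0$. Its successive differences along arm $i$, ending with the last coefficient, are $p_i^{(m)}$ nonnegative integers with sum $d$. Distribute these *multiplicities* in any way among the branches of arm $i$, giving $d(f)$ of them to $f$.

Define a dimension vector $\beta$ as follows. Put $\beta_0=d$. At the $j$-th vertex of an arm, let $\beta$ be the sum of the multiplicities given to $f_{j+1},\dots,f_k$.

**Proposition 5.1.** *If $\Lambda\cong\Lambda(\mathbf f;E)$ and $E$ has $m$-weight at least $m+1$, then $\beta$ is a multiple of a root of $\Lambda$.*

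*Proof.* **Step 1: a rigid triple.** Choose generic eigenvalues with the given multiplicities, subject to total trace zero. By Crawley-Boevey's solution of the additive Deligne–Simpson problem [CB, Theorem 1], there is an irreducible triple $A_1^0,A_2^0,A_3^0$ of diagonalisable $d\times d$ matrices with these spectra and with sum zero.

Let $\mathfrak z_i$ be the centraliser of $A_i^0$. The sequence
$$0\to\mathbb C\to\mathfrak z_1\oplus\mathfrak z_2\oplus\mathfrak z_3\xrightarrow{(z_1-z_3,\ z_2-z_3)}\mathfrak{gl}_d^{\,2}\xrightarrow{[A_1^0,r_1]+[A_2^0,r_2]}\mathfrak{sl}_d\to0 \tag{5.1}$$
is exact. Indeed, it is a complex, and irreducibility gives exactness except possibly at $\mathfrak{gl}_d^2$. Its Euler characteristic vanishes, because $\sum\dim\mathfrak z_i=d^2+2$ for a real root.

**Step 2: deforming the triple.** Let $O=\mathbb C[[s,\varepsilon]]$, with maximal ideal $\mathfrak n$. For a branch $f$, let $g_f(x)=\prod(x-\xi)$, the product over the $d(f)$ eigenvalues assigned to $f$. Put
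$$\hat f=g_f+s\big(\varepsilon^{-2d(f)}f(\varepsilon^2x,\varepsilon^{2m}t)-x^{d(f)}\big),\qquad \hat E=s\,\varepsilon^{-2m-2}E(\varepsilon^2x,\varepsilon^2y,\varepsilon^{2m}t).$$
These contain no negative powers of $\varepsilon$. For each root $\xi$ of $g_f$, let $x=\phi_\xi(t)\in O[[t]]$ be the solution of $\hat f=0$ with constant term $\xi$.

Consider commuting pairs $(A_i,B_i)=\gamma_i(Y_i,Z_i)\gamma_i^{-1}$. Here $\gamma_i\equiv1\pmod{\mathfrak n}$, $Z_i\in\mathfrak n\mathfrak z_i$, and $Y_i=\phi_\xi(Z_i)$ on the $\xi$-eigenspace of $A_i^0$. We choose these data and $c\in\mathfrak n$ so that
$$r_1=B_1-B_3-\partial_x\hat E,\quad r_2=B_2-B_3-\partial_y\hat E,\quad r_3=A_1+A_2+A_3+\partial_t\hat E-c$$
all vanish. The derivatives are evaluated at $(A_1,A_2,B_3)$.

Suppose that all $r_i$ vanish modulo $\mathfrak n^k$; this holds for $k=1$. The identities $[A_i,B_i]=0$ and $\sum_{b}[b,\partial_b\hat E]=0$ give
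$$[A_1,r_1]+[A_2,r_2]+[r_3,B_3]=0.$$
Hence $[A_1^0,r_1]+[A_2^0,r_2]\equiv0\pmod{\mathfrak n^{k+1}}$. By (5.1), changing the $Z_i$ in order $k$ kills $r_1$ and $r_2$ modulo $\mathfrak n^{k+1}$. Again by (5.1), changing $\gamma_1,\gamma_2$ and $c$ in order $k$ then kills $r_3$ modulo $\mathfrak n^{k+1}$. The second change does not affect $r_1,r_2$ to this order, because the $B_i$ and $\hat E$ vanish modulo $\mathfrak n$. By induction we obtain a solution over $O$.

**Step 3: a representation.** At vertex $j$ of arm $i$, put the sum of the blocks of $(A_i,B_i)$ assigned to $f_{j+1},\dots,f_k$. Let $a_j$ be the projection, and let $a_j^*$ be $\hat f_j(A_i,B_i)$ followed by the inclusion. Modulo $\mathfrak n$ this representation is simple, since the triple is irreducible, the $a_j$ are surjective, and the $a_j^*$ are injective. So it is absolutely simple over the fraction field of $O$.

Now multiply the $x$-loops by $\varepsilon^2$, the $t$-loops by $\varepsilon^{2m}$, and $a_j,a_j^*$ by $\varepsilon^{d(f_j)}$. Put $f^s=x^{d(f)}+s(f-x^{d(f)})$, and let $K$ be an algebraic closure of $\mathbb C((s))$. We obtain a representation over $K[[\varepsilon]]$ with three properties:

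* it is absolutely simple over $K((\varepsilon))$;
* all arrows vanish modulo $\varepsilon$;
* it satisfies the relations of $\Lambda(\mathbf f^s;sE)$, modified by polynomials whose coefficients are divisible by $\varepsilon$.

**Step 4: limits.** Let $\theta\in\beta^\perp$ be rational. King's moduli space of $\theta$-semistable representations is projective over the affine quotient [Ki]. So, after a finite extension of $K((\varepsilon))$ and a change of basis, our representation has a $\theta$-semistable reduction at $\varepsilon=0$. All traces of cycles vanish on this reduction, so it is nilpotent. It satisfies the unmodified relations of $\Lambda(\mathbf f^s;sE)$.

The moduli space of nilpotent $\theta$-semistable representations is projective. Hence the set of $s\in\mathbb A^1$ for which $\Lambda(\mathbf f^s;sE)$ has a $\theta$-semistable module of dimension $\beta$ is closed. It contains the generic point, so it contains $s=1$. Now apply (R). ∎

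**Corollary 5.2.** *Suppose that $E$ has $m$-weight at least $m+1$.*

1. *If each arm has at least two branches and begins with a branch of degree 1, then $\Delta^{(m)}$ is Dynkin.*
2. *Suppose arm 2 has at least three branches, and that among $p_1^{(m)},p_3^{(m)}$ one is at least 2 and the other is at least 3. Then some root has a coefficient equal to 3.*

*Proof.* (1) Otherwise $\Delta^{(m)}$ contains an extended Dynkin star, with minimal imaginary root $\delta$. Apply the proposition to the real roots $\alpha_0+k\delta$, distributing the multiplicities in their natural order. At a neighbour $w$ of $0$ we get $\beta_w/\beta_0=k\delta_w/(1+k\delta_0)$. This gives infinitely many roots, contradicting Theorem A.

(2) Use the highest root of an $E_6$ subdiagram, with multiplicities $1,1,1$ on arm 2. Give one of these to each of the first three branches. Then $\beta$ takes the values $3,2,1$ along that arm. So $\beta$ is primitive, and hence is a root. ∎

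## 6. Removing the interaction

Fix $m$. Call an arm *bounded* if all its branches have degree at most $m$. Write $p_i$ for the degree of arm $i$, and put
$$A=\mathbb C\langle x_1,x_2,x_3\rangle\big/\big(x_1+x_2+x_3,\ \ x_i^{p_i}\text{ for the bounded arms}\big).$$
Say that *powers span through degree $D$* if $A/[A,A]$ is spanned in each degree $d\le D$ by $x_1^d,x_2^d,x_3^d$.

**Lemma 6.1.** *Powers span through degree $D$ in the following cases.*

| Degrees occurring among the bounded arms | $D$ |
|---|---|
| $2$ | $3$ |
| $2,3$ | $5$ |
| $1,1$, or $2,2$ | $\infty$ |
| $2,3,r$ with $r\le5$ | $\infty$ |

*Proof.* By symmetry, we may use any two of the generators, say $x$ and $y$. We list the nonzero cyclic words involving both letters.

* If $x^2=0$, those of degree at most 3 are $xy$ and $xy^2$.
* If $x^2=y^3=0$, those of degree at most 5 are $xy$, $xy^2$, $(xy)^2$ and $xyxy^2$.
* If $x^2=y^2=0$, they are the $(xy)^k$.

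There is at most one in each degree $d$, and it occurs in $(x+y)^d$ with positive coefficient. The case $1,1$ is trivial.

For the last row, let $\Pi$ be the preprojective algebra of the Dynkin star $(2,3,r)$. Let $\Pi'$ be defined by the same relations, omitting the one at the centre. Then $\Pi'$ is a free gluing of three arms, and its corner at the centre is the free product $A'$ of the algebras $\mathbb C[x_i]/(x_i^{p_i})$. So $\Pi'/[\Pi',\Pi']$ is the direct sum of the span of the cycles lying in one arm and the span of the mixed cyclic words of $A'$.

The space $\Pi/[\Pi,\Pi]$ vanishes in positive degrees [EE]. Projecting to the second summand, we see that every mixed word is congruent, modulo commutators and powers of the $x_i$, to an element of $A'(x_1+x_2+x_3)$. ∎

**Proposition 6.2.** *Suppose that powers span through degree $D<\infty$ and that $E$ has $m$-weight at least $m+2$. Then $\Lambda(\mathbf f;E)\cong\Lambda(\mathbf f';E')$, where $E'$ has $m$-weight greater than $D$ and corresponding branches have the same initial forms for the $m$-weight. If powers span in all degrees and the algebra is finite-dimensional, we can take $E'=0$.*

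*Proof.* **Step 1: Hamiltonian flows.** Let $F=\mathbb C\langle\!\langle x_1,t_1,x_2,t_2,x_3,t_3\rangle\!\rangle$. Let $N_E\subset F$ be the ideal generated by the relations (4.1). It contains
$$\omega=\sum_i[x_i,t_i]=[x_1,t_1-t_3]+[x_2,t_2-t_3]+[x_1+x_2+x_3,t_3].$$
For a cyclic series $K$ in $F$, define a derivation by $D_Kt_i=\partial_{x_i}K$ and $D_Kx_i=-\partial_{t_i}K$. Then $D_K\omega=0$. Let $\bar K$ be the image of $K$ in $F/N_0=\mathbb C\langle\!\langle x,y,t\rangle\!\rangle$.

Suppose that $E$ and $K$ have weight at least $w\ge m+2$. Then $D_K$ raises weight, and we claim that
$$\exp(D_K)N_E=N_{E'},\qquad E'\equiv E-\bar K\pmod{\text{weight}>w}. \tag{6.1}$$
By the implicit function theorem, the ideal on the left has generators
$$t_1-t_3-C_x,\qquad t_2-t_3-C_y,\qquad x_1+x_2+x_3+C_t,$$
where $C_x,C_y,C_t$ are series in $x,y,t$. It contains $\omega$, so $[x,C_x]+[y,C_y]+[t,C_t]=0$. Thus $xC_x+yC_y+tC_t$ is invariant under cyclic rotation. Dividing its component of length $k$ by $k$, for each $k$, gives a series $E'$ with cyclic derivatives $C_x,C_y,C_t$.

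Modulo $N_0$, the derivation $D_K$ sends $t_1-t_3$, $t_2-t_3$ and $\sum x_i$ to $\partial_x\bar K$, $\partial_y\bar K$ and $-\partial_t\bar K$. This gives the congruence in (6.1).

**Step 2: flows that preserve the algebra.** We use three kinds of $K$. Below, $\xi\in F$.

*(i) $K$ is a word in one pair $x_i,t_i$.* The flow fixes $[x_i,t_i]$ and induces an automorphism of $\mathbb C[[x_i,t_i]]$ that preserves initial forms. It therefore gives an isomorphism $\mathbb A(\mathbf f)\to\mathbb A(\mathbf f')$, where $\mathbf f'$ consists of the transformed branches.

*(ii) $K=\xi[x_i,t_i]$.* In $\mathbb A(\mathbf f)$, the derivation sends $x_i,t_i$ to $[x_i,\xi],[t_i,\xi]$, and it kills the other loops at $0$. It extends to $\mathbb A(\mathbf f)$ by $a_1\mapsto-\xi a_1$ and $a_1^*\mapsto a_1^*\xi$ on arm $i$, and by zero on the remaining generators.

*(iii) $K=\xi P(x_i,t_i)$, where arm $i$ is bounded and $P$ is an ordered lift of $f_1\cdots f_k$.* We show that $D_K$ again extends to $\mathbb A(\mathbf f)$.

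For $g\in\mathbb C[[x,t]]$, write $g'$ and $g''$ for left and right multiplication by $g$ along arm $i$. Choose divided differences $g_x,g_t$, homogeneously in each weight, such that
$$g'-g''=(x'-x'')g_x+(t'-t'')g_t.$$
In $\mathbb A(\mathbf f)$ we have $D_Kx_i=-P_t\xi$ and $D_Kt_i=P_x\xi$ for one such choice, and $D_K$ kills the other loops at $0$. Two choices differ by $((t'-t'')h,-(x'-x'')h)$ for some $h$. The resulting derivations differ by one of kind (ii), so we may use any choice.

Put $G_j=f_{j+1}\cdots f_k$, so that $G_je_j=0$. Choose recursively
$$(G_{j-1})_\bullet=(f_j)_\bullet G_j''+f_j'(G_j)_\bullet\qquad(\bullet=x,t).$$
Put $\xi_{jl}=a_j^*\cdots a_1^*\,\xi\,a_1\cdots a_l$. This element is killed by $G_j'$ and by $G_l''$. Define $\delta$ to be zero on the other arms, and on arm $i$ put
$$\delta(xe_j)=-(G_j)_t\,\xi_{jj},\qquad \delta(te_j)=(G_j)_x\,\xi_{jj},\qquad\delta a_j=0,\qquad\delta a_j^*=J_j\,\xi_{j,j-1},$$
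where $J_j=(f_j)_t(G_j)_x-(f_j)_x(G_j)_t$.

We check the relations, abbreviating $f=f_j$, $G=G_j$ and $J=J_j$:

* $\delta([x,t]e_j)=(G'-G'')\xi_{jj}=0$.
* $\delta(xa_j-a_jx)=-f_tG''\xi_{j-1,j}=0$, and similarly for $t$.
* $\delta(xa_j^*-a_j^*x)=\big(G_t(f'-f'')+f_tG''+(x'-x'')J\big)\xi_{j,j-1}=f_tG'\xi_{j,j-1}=0$, and similarly for $t$.
* $\delta(a_ja_j^*)=f'J\,\xi_{j-1,j-1}=\delta(fe_{j-1})$.
* $\delta(a_j^*a_j)=J\,\xi_{jj}=\delta(fe_j)$.
* $\delta(f_ke_{k-1})=0$, because $G_{k-1}=f_k$.

Give $a_j$ and $a_j^*$ weight $d(f_j)/2$. The extensions in (ii) and (iii) raise weight by at least $w-m-1\ge1$. So they exponentiate to automorphisms of $\mathbb A(\mathbf f)$ compatible with $\exp D_K$. For all three kinds, (6.1) therefore gives $\Lambda(\mathbf f;E)\cong\Lambda(\mathbf f';E')$.

**Step 3: iteration.** Let $E_w$ be the part of $E$ of least weight, and suppose $w\le D$. Modulo the $\bar K$ of kind (ii), the variable $t$ is central. The initial form of $P$ in (iii) is a nonzero multiple of $x^{p_i}$ plus a multiple of $t$. By the spanning hypothesis and induction on the power of $t$, the series $E_w$ is a sum of initial forms of series $\bar K$ of the three kinds, each of weight $w$.

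Applying these flows in turn removes $E_w$. Initial forms of branches are unchanged, so the bounded arms and their degrees are unchanged, and we can repeat.

For the last assertion, suppose $\operatorname{rad}^N\Lambda=0$. Changing defining relations by paths of length greater than $N$ does not change the closed ideal they generate. So once $E'$ has sufficiently large weight, we can replace it by $0$. ∎

## 7. ADE normal forms

**Theorem 7.1.** *Every algebra in Theorem B is derived equivalent to a finite-dimensional algebra $\Lambda(\mathbf f;0)$ whose arm degrees are, up to order,*
$$(1,1,r),\qquad(2,2,r),\qquad\text{or}\qquad(2,3,r)\text{ with }r\le5,$$
*where $r$ is finite.*

*Proof.* Start from Proposition 4.1. Increasing $m$ never decreases the $m$-weight of $E$. Also, Proposition 6.2 preserves the degree of each branch of degree at most $m$, and it keeps the other degrees above $m$.

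**Case (I), path.** Apply Proposition 6.2 with $m=1$ and $D=\infty$. The result has degrees $(1,1,r)$.

**Case (I), three arms.**

1. By Corollary 5.2(1), $\Delta^{(2)}$ is Dynkin. So some arm has $p^{(2)}=2$, and consists of two branches of degree 1.
2. Apply Proposition 6.2 with $m=1$ and $D=3$. Now $E$ has order at least 4.
3. Hence $\Delta^{(3)}$ is Dynkin, and a second arm has $p^{(3)}\le3$. This arm has at least two branches. So each has degree at most 2, and the arm has degree 2 or 3.
4. If it has degree 2, apply Proposition 6.2 with $m=1$ and $D=\infty$. This gives $(2,2,r)$.
5. If it has degree 3, apply Proposition 6.2 with $m=2$ and $D=5$. Now $E$ has $m$-weight at least 6 for every $m\ge2$.
6. Hence $\Delta^{(5)}$ is Dynkin, and the third arm has $p^{(5)}\le5$. It has at least two branches. So each has degree at most 4, and the arm has degree $r\le5$.
7. Apply Proposition 6.2 with $m=4$ and $D=\infty$. This gives $(2,3,r)$.

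**Cases (II) and (III).** No root has a coefficient 3. In case (II) we have $p_3^{(2)}=2$, so Corollary 5.2(2) forces $p_1^{(2)}=2$. Arm 1 therefore consists of two branches of degree 1. Apply Proposition 6.2 with $m=1$ and $D=3$.

In both cases, $E$ now has order at least 4, arm 1 has degree 2, and arm 3 is one branch of degree at least 2. By Corollary 5.2(2) with $m=3$, that degree is exactly 2. Apply Proposition 6.2 with $m=2$ and $D=\infty$. This gives $(2,2,r)$.

Finally, add $x^N$, with $N$ large, to any branch of infinite degree. As at the end of §6, this does not change the algebra. ∎

## 8. Geometric realisation

**Proposition 8.1.** *Each algebra $\Lambda(\mathbf f;0)$ in Theorem 7.1 is the contraction algebra of a crepant resolution of an isolated cDV singularity.*

*Proof.* Let $\mathbb T$ be a finite oriented tree, possibly with outgoing half-edges, which we call *legs*. Label each edge and leg $e$ with a branch $f_e$ of finite degree.

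Define a complete $\mathbb C[[t]]$-algebra $\mathcal B(\mathbb T)$ as follows. It has a loop $x_{e,v}$ at each end $v$ of each edge or leg, and arrows $a_e,a_e^*$ for each edge $e:v\to w$. The relations for such an edge are
$$x_{e,v}a_e=a_ex_{e,w},\quad a_e^*x_{e,v}=x_{e,w}a_e^*,\quad a_ea_e^*=f_e(x_{e,v},t),\quad a_e^*a_e=f_e(x_{e,w},t).$$
For a leg we impose $f_e(x_{e,v},t)=0$. At each vertex we impose $\sum_{\rm out}x_{e,v}=\sum_{\rm in}x_{e,v}$.

Multiplying $f_e$ by a unit does not change the algebra. When $E=0$, the relations (4.1) make $t$ central. So $\Lambda(\mathbf f;0)=\mathcal B(\mathbb T)$ for an outward-oriented star with three legs.

**Step 1: $\mathcal B(\mathbb T)$ is Jacobian.** Up to a unit, each $f_e$ equals $x-C'(t)$ or $t-G'(x)$, with $C$ or $G$ of order at least 2. Put a loop $t_v$ at each vertex. For an edge $v\to w$ take, respectively, the potential
$$t_vaa^*+C(t_v)-t_wa^*a-C(t_w)$$
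or
$$\big(t_vx_v-G(x_v)-x_vaa^*\big)-\big(t_wx_w-G(x_w)-x_wa^*a\big).$$
In the first case the $x$-loops are eliminated, by $x_v=aa^*+C'(t_v)$ and $x_w=a^*a+C'(t_w)$. For a leg take $C(t_v)$ or $t_vx_v-G(x_v)$.

The cyclic derivatives of the sum of these potentials imply that $t=\sum t_v$ is central. They then give exactly the relations above.

**Step 2: unfolding.** Replace each $f_e$ by its Weierstrass polynomial. Factor it as $\prod_{l=1}^{d}(x-\xi_l)$ over a common extension $O'=\mathbb C[[t^{1/N}]]$. Subdivide $e$ into $d$ pieces labelled by these factors. Let $\Delta$ be the resulting graph, omitting its legs.

After eliminating the loops, the algebra of the subdivided tree is the completed deformed preprojective algebra $\Pi^\lambda$ of $\Delta$ over $O'$, where $\lambda_v=\sum_{\rm in}\xi-\sum_{\rm out}\xi$. Let $\epsilon$ be the sum of the idempotents of the original vertices. Sending $a_e,a_e^*$ to the paths along $e$ gives an isomorphism
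$$\mathcal B(\mathbb T)\otimes_{\mathbb C[[t]]} O'\cong\epsilon\,\Pi^\lambda\epsilon. \tag{8.1}$$

The map is surjective because every backtrack along $e$ is a polynomial in $x$. It is injective because every finite-length module $V$ of the left side extends to $\Pi^\lambda$. To see this, put at the $k$-th subdivision point of $e:v\to w$ the subspace of $V_v\oplus V_w$ spanned by
$$\Big(y\prod_{l\le k}(x-\xi_l),\ ya\Big)\quad(y\in V_v),\qquad\Big(y'a^*,\ y'\prod_{l>k}(x-\xi_l)\Big)\quad(y'\in V_w).$$
For $k=0$ and $k=d$ these subspaces are copies of $V_v$ and $V_w$. On the $k$-th piece use the forward map $(x-\xi_k,1)$ and the backward map $(1,x-\xi_k)$. For a leg take $V_w=0$.

**Step 3: an affine extension.** Appending a branch to an arm adds a vertex. Killing the idempotent of that vertex recovers the previous algebra. We enlarge our star as follows.

* For degrees $(2,3,r)$, append branches $x$ to the third arm until it has degree 5. Then append $x-c(t)$, and call the last vertex $\infty$. Now $\Delta=\widetilde E_8$.
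* In the other cases, extend the two short arms to degree 2. Append two branches $x$ to the remaining arm, creating vertices $w,w'$ in this order. Attach a new vertex $\infty$ to $w$ by an edge labelled $x$, and give it a leg $x-c(t)$. Now $\Delta$ has type $\widetilde D$.

Call the enlarged algebra $\mathcal B$. The minimal imaginary root $\delta$ has $\delta_\infty=1$. It varies linearly along each subdivided edge or leg, taking the value $0$ at the free end of a leg. Therefore $\lambda\cdot\delta$ is a linear combination of the sums of the roots of the $f_e$. It lies in $t\mathbb C[[t]]$, and $c$ occurs in it with coefficient $-1$. Choose $c$ so that $\lambda\cdot\delta=0$.

**Step 4: a noncommutative crepant resolution.** By Crawley-Boevey and Holland [CBH], $\Pi^\lambda$ is flat over $O'$, and $e_\infty\Pi^\lambda e_\infty$ is commutative. The special fibre of $\Pi^\lambda$ is the endomorphism algebra of the sum of the indecomposable maximal Cohen–Macaulay modules over a Du Val singularity $R_0$, with $e_\infty$ corresponding to $R_0$.

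By (8.1), $\mathcal B$ is flat over $\mathbb C[[t]]$, and $R=e_\infty\mathcal Be_\infty$ is commutative with $R/t=R_0$. So $R$ is a cDV singularity. The $R$-module $M=\mathcal Be_\infty$ is maximal Cohen–Macaulay, because $M/t$ is so over $R_0$. The composite
$$\mathcal B/t\to\operatorname{End}_R(M)/t\hookrightarrow\operatorname{End}_{R_0}(M/t)$$
is an isomorphism. By Nakayama's lemma and flatness, $\mathcal B\cong\operatorname{End}_R(M)$, and this $R$-module has depth 3.

Since $\mathcal B$ is Jacobian, each simple module $S_v$ has the standard complex of projectives
$$0\to P_v\to P^2\to P^1\to P_v\to S_v\to0.$$
It is exact except possibly at its two leftmost terms [BIRS, Proposition 3.3]. Its projective part is the $\mathcal B$-dual of the same complex for the simple module $S_v^{\rm op}$ on the other side. So the homology at those two terms is $\operatorname{Ext}^i(S_v^{\rm op},\mathcal B)$ for $i=0,1$. These groups vanish by depth. Hence $\mathcal B$ has global dimension 3. It is a basic noncommutative crepant resolution of $R$, and $R$ is a summand of $M$.

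**Step 5: the contraction.** By Wemyss's Auslander–McKay correspondence [W, Theorem 4.10], such an algebra comes from a crepant resolution $\mathcal X\to\operatorname{Spec}R$. The vertices other than $\infty$ index the curves over the closed point.

Contract only the curves of the original vertices, and complete at the image point. This gives a crepant resolution of a cDV singularity. Its contraction algebra is the quotient of $\mathcal B$ by the added idempotents [DW, W], which is $\Lambda(\mathbf f;0)$. This algebra is finite-dimensional, so by [DW] the contraction is an isomorphism away from the closed point. The singularity is therefore isolated. ∎

**Proof of Theorem B.** By Theorem 7.1 and Proposition 8.1, $\Lambda$ is derived equivalent to the contraction algebra of a crepant resolution of an isolated cDV singularity. By August's theorem [Au], the basic algebras derived equivalent to such an algebra are exactly the contraction algebras of the iterated flops of that resolution. These flops are again crepant resolutions, and $\Lambda$ is basic. ∎

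**Proof of Corollary C.** By Theorems A and B, the algebras in question are exactly the contraction algebras with $n$ simple modules of crepant resolutions of isolated cDV singularities. Two such algebras are derived equivalent if and only if the singularities are isomorphic [JKM]. ∎
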